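\documentclass[12pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\rp}{\mathbb{RP}}
\newcommand{\re}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newtheorem{prop}{Proposition}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{thm}{Theorem}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\begin{document}
\title{A Closed Affine Four-Manifold with Nonzero Euler Characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

In \cite{benzecri} Benz\'ecri proves that a closed surface with an affine
structure has Euler characteristic zero. An affine structure is an atlas of
charts in $\re^n$ with affine transition maps, and so is a special kind of
$\rp^n$ structure. General $\rp^2$ structures behave very differently: each
closed surface of genus $g\ge2$ has a $(16g-16)$-dimensional family of convex
ones \cite{goldman}, whose degenerations are studied by Loftin in
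\cite{loftin}. The cone over a convex projective manifold has closed affine
quotients, but these carry a nowhere vanishing radial vector field. Around
1955, Chern conjectured that every closed affine manifold has Euler
characteristic zero. We show that this is false.

\begin{thm}\label{main}
There is a closed affine $4$-manifold with nonzero Euler characteristic.
\end{thm}

Products give examples in every dimension divisible by $4$. We do not settle
the dimensions $6,10,\dots$. Theorem \ref{main} follows from Theorem
\ref{precise} below and from Smillie's construction \cite{smillie} of a closed
oriented $4$-manifold with $\chi\ne0$ whose tangent bundle has a flat
connection. Smillie's connection is not required to be torsion-free.

In \cite{loftin}, ends of a surface are classified by their holonomy, and
two ends fit together across a neck when their data are opposite. Our manifold
is also made by matching ends with diagonal holonomy, though it is far from
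convex and we use no analysis of affine spheres. We begin with a developing map
which is branched along surfaces, called walls. In Section \ref{formal} we
realize any flat connection on the tangent bundle, after a change of topology,
by a branched structure whose walls are polyhedral spheres of two shapes, flat
and bent. In Sections \ref{bent} and \ref{flat} we convert these spheres into
tori with standard neighborhoods, called tubes. Each tube has a period, which
is proportional to the logarithm of its holonomy. The periods can be made very
small because the tori are nearly straight.

It remains to remove the tubes and fill the holes. In Section \ref{plugs} we
build plugs, which have the same boundary as tubes of period one. The plugs
contain walls of their own, and these are converted to tubes along with all the
others. We arrange that the sum of all the periods equals the number of boundary
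components of the plugs. In a suitable finite cover every tube then has period
one, and there are as many holes as boundary components. In Section \ref{glue}
we glue them in pairs.

Milnor \cite{milnor} extended Benz\'ecri's theorem to flat connections with
torsion. In higher dimensions, the main results toward Chern's conjecture are
those of Kostant--Sullivan \cite{ks} for complete manifolds, Hirsch--Thurston
\cite{ht} for amenable holonomy, and Klingler \cite{klingler} for manifolds
with parallel volume. See \cite{av} for a survey. Our examples lie in none of
these classes; in particular the holonomy of a tube does not preserve volume.
Proofs of the full conjecture have been announced in the preprints
\cite{cocos,ge}, and Theorem \ref{main} is incompatible with them.

We should also mention the sources of the method. The spheres of Section
\ref{formal} are analogs of the wrinkles of Eliashberg--Mishachev
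\cite{wrinkle}. The plan of reducing an existence problem to filling standard
holes is due to Thurston \cite{thurston}; see also Borman--Eliashberg--Murphy
\cite{bem}. The last gluing was suggested by Hirsch's foliation \cite{hirsch},
in which the boundary of a solid torus is glued to the boundary of a thinner,
longer one inside it. For a flexibility theorem in conformal geometry, see
Kapovich \cite{kapovich}. Besides Smillie's example, we use the $h$-principles
of Smale--Hirsch and Gromov--Phillips \cite{em} and two low-dimensional bordism
groups.

\section{Branched affine manifolds}\label{branched}

\subsection{Walls and windows}
Write points of $\re^4$ as $(w,t)$, with $w=(x,y,z)$, and call $t$ time.
Manifolds are oriented and may be disconnected, and identifications preserve
orientation. The models below are symmetric under $z\mapsto-z$, which we use to
correct orientations. Corners of boundaries are rounded without comment.

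A \emph{branched affine manifold} is a compact $4$-manifold $X$ with finitely
many disjoint closed surfaces in its interior, the \emph{walls}, and an affine
structure on their complement, the \emph{regular part}. Near each point of a
wall, $X$ must be the double cover of a ball in $\re^4$ branched along an
unknotted piecewise smooth disk. Two such manifolds have \emph{the same
boundary} if neighborhoods of their boundaries are affinely isomorphic.

The holonomy around a wall is trivial, so the tangent bundle of the regular part
extends to a flat bundle $E$ over $X$. Every boundary component below carries
the parallel vector field $\partial/\partial t$ of the coordinates in which it
is introduced. Let $e(X)$ be the Euler number of $E$ relative to this field. It
is additive under gluing. If $X$ is closed and has no walls, then
$e(X)=\chi(X)$.

We use four operations.
\begin{enumerate}
\item \emph{Adding a sheet.} Add a flat torus as a new component. We take it so
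large that any bounded part of $\re^4$ under discussion embeds in it.
\item \emph{Moving a wall} by an isotopy, in a region where $X$ is a branched
double cover.
\item \emph{Opening a window.} Let $P\subset\re^4$ be a flat or folded
$3$-ball, and take two disjoint affine embeddings of a neighborhood of $P$ in
the regular part. The two images of $P$ are the \emph{mouths}. Cut along both
and reglue crosswise, so that a path entering one mouth leaves the other. This
creates the wall $\partial P$.
\item \emph{Joining.} Suppose two disks in the walls are the ends of a prism
(a disk times an interval), and the rest of the prism has two disjoint lifts to
the regular part, continuing the two local sheets at each end. Replace the two
disks by the lateral annulus of the prism.
\end{enumerate}
Topologically, (3) is surgery on a pair of points. Operation (4) is surgery on
the circle which runs along the prism in one sheet and returns in the other, and
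this circle has trivial holonomy. In both cases $E$ extends over the trace of
the surgery. Thus none of the operations changes $e(X)$.

\subsection{Boxes and tubes}
Let $N_s$ denote the closed $s$-neighborhood in the sup norm. Consider the
disks
\begin{align*}
\Lambda_0&=[-1,1]\times\{0\}\times[-1,1],\\
\Lambda_1&=\big([0,1]\times\{0\}\cup\{0\}\times[0,1]\big)\times[-1,1]
\end{align*}
in $\re^3$, with boundary curves $\Gamma_0,\Gamma_1$. The disk $\Lambda_1$ has
a \emph{horizontal leg} in $y=0$ and a \emph{vertical leg} in $x=0$.

A \emph{box of width $s$} is a wall $\partial(\Lambda_i\times[0,T])$, $T\ge1$,
together with a neighborhood, its \emph{collar}, isomorphic to the branched
double cover of $N_s(\partial(\Lambda_i\times[0,T]))$. It is \emph{flat} if
$i=0$ and \emph{bent} if $i=1$. Its \emph{axis} is the $t$ direction, and its
\emph{ends} are the faces $t=0,T$. Collars of distinct walls are always
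required to be disjoint. By rescaling, any positive amount of room suffices in
the direction of the axis. For a flat box the same is true of the normal
direction $y$.

Let $C$ be a solid torus neighborhood of $\Gamma_i$, and let $\hat C$ be its
preimage in the double cover of $\re^3$ branched along $\Gamma_i$. For a
diagonal matrix $A$, the \emph{tube of period $\epsilon$} is
$\hat C\times\re/\epsilon\Z$ with the developing map
\begin{equation}\label{sweep}
(w,t)\mapsto(e^{tA}w,t).
\end{equation}
We fix $C$ and $A$ in Section \ref{plugs}. The $k$-fold cyclic cover of a tube
of period $\epsilon$ is a tube of period $k\epsilon$. A \emph{marking} of $X$
is a class $\phi\in H^1(X,\Q/\Z)$ which vanishes on $\partial X$, and which on
each tube vanishes on $\hat C$ and takes the value $\epsilon$ on the circle
factor.

\subsection{Closing a box}\label{closing}
Given a box and a rational $\epsilon>0$, choose the time coordinate so that $0$
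is slightly before one end and $\epsilon$ is slightly after the other. Let
$P\subset\re^3$ be a rectangular block whose interior contains $\Lambda_i$ and
$C$. Suppose that, for $0\le s\le\epsilon$, the double cover around the box
extends over $e^{sA}C$ at all times in $[0,\epsilon]$, and over $e^{sA}P$ at
times near the ends.

Move the wall to its image under (\ref{sweep}). In each of the two sheets, open
a window with mouths $P\times\{0\}$ and $e^{\epsilon A}P\times\{\epsilon\}$,
identified by $(w,t)\mapsto(e^{\epsilon A}w,t+\epsilon)$. Then join the two
ends of the box through these windows. This replaces the box by a tube of
period $\epsilon$ and two flat boxes $\partial P$. A marking extends: each
window adds a free generator to $H_1$, represented by the circle along the tube
in one sheet, and joining identifies these two generators. Give both the value
$\epsilon$.

\section{Formal structures}\label{formal}

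\subsection{Pushing a hypersurface backward}
Let $U\subset\re^3$ be open, $Q\subset U$ a closed rectangular block, and $c$ a
continuous piecewise affine function on $Q$. Suppose that $u,u'$ are continuous
on $U$ and
\begin{equation}\label{step}
u<c<u'\ \text{ on }\partial Q,\qquad u<u'\ \text{ off }Q.
\end{equation}
Nothing is assumed inside $Q$. There is nevertheless a branched region with
lower boundary the graph of $u$ and upper boundary the graph of $u'$.

To see this, open a window along the graph of $c$ between $U\times\re$ and a
new sheet. Over an interior point of $Q$ there are now two vertical lines. The
first rises from the old sheet into the new one, and the second rises from the
new sheet into the old one. Lift the graph of $u$ to the first line and discard
what is below it. Lift the graph of $u'$ to the second line and discard what is
above it. Off $Q$, keep the part of the old sheet between the graphs. Keep the
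rest of the new sheet. By (\ref{step}) these fit together. The resulting region
has trivial linear holonomy, and its wall is the graph of $c|_{\partial Q}$.
Several disjoint blocks may be treated at once.

\begin{lem}\label{push}
There is a constant $\delta\in(0,\frac1{10})$ with the following property. Let
$u,v$ be smooth functions on $U$ with $u<v$ outside a compact set. Then there is
a branched region with lower boundary the graph of $u$ and upper boundary the
graph of $v$, which outside a compact set is the ordinary region between them.
Its linear holonomy is trivial, and its walls are boxes of width $\delta$.
\end{lem}

\begin{proof}
We first pass from $u_0=0$ to $u_4=-1$ over $\re^3$ in four periodic stages.
Let $d_i$ be the distance from the $i$th coordinate to $\Z$. The blocks of stage
$j$ are the components of the set in the second column.
\begin{center}\small
\begin{tabular}{|c|l|l|l|}
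\hline
$j$&blocks&$c$&bounds on $u_j$\\ \hline
1&all $d_i\ge.01$&$1$&$\le2$; $\le-8$ if all $d_i\ge.02$\\
2&one $d_i\le.04$, others $\ge.05$&$13-500d_i$&$\le14$; $\le-6$ if two $d_i\ge.06$\\
3&one $d_i\ge.1$, others $\le.07$&$20-50d_i$&$\le16$; $\le-3$ if some $d_i\ge.48$\\
4&all $d_i\le.49$&$-2$&$u_4=-1$\\ \hline
\end{tabular}
\end{center}
On the boundary of each block, $u_{j-1}<c$. At stage 2, either $d_i\le.02$ and
$c\ge3$, or $u_1\le-8<c$. At stage 3, either $d_i=.1$ and $c=15$, or
$u_2\le-6<c$. The other two stages are immediate. The lower bounds which
(\ref{step}) imposes on $u_j$ are strictly below the upper bounds in the table,
so a continuous periodic $u_j$ exists. The walls of stages 1 and 4 are flat
boxes, and those of stages 2 and 3 are bent boxes. By periodicity there is a
$\delta$ such that each has a collar of width $2\delta$ inside the region built
at its own stage.

Now choose a compact $K\subset U$ and a smooth $h>0$ with $u-h<v$ on $U$ and
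$u+20h<v$ off $K$. Choose cutoff functions $\chi_1,\dots,\chi_4$, equal to $0$
on $K$ and to $1$ outside a compact set, with $\chi_{j-1}=0$ near the closure
of $\{\chi_j<1\}$. Shrink the periodic pattern to a fine mesh, and at stage $j$
pass to the graph of
$$u+h\big[(1-\chi_j)u_j+\chi_j(16+j)\big].$$
Use just those blocks which meet $\{\chi_j<1\}$. On a block with center $p$,
replace $c$ by $h(p)c$ plus the affine approximation to $u$ at $p$. The graphs
increase off the blocks. Near each block, after an affine change of
coordinates, the lower graph tends uniformly to that of the periodic model as
the mesh tends to $0$, and the upper graph is at least as high as in the model
up to an error tending to $0$. So (\ref{step}) holds and the boxes have width
$\delta$. The last graph lies below that of $v$, and we finish with the
ordinary region between them.
\end{proof}

\subsection{Realization}
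A \emph{formal structure} on a compact smooth $4$-manifold $M$ consists of a
flat affine bundle with linear part $E$, a section, and an isomorphism
$TM\to E$. It is \emph{genuine} where the isomorphism is the derivative of the
section. There it defines an affine structure.

\begin{prop}\label{realize}
Let $M$ have a formal structure which is genuine near $\partial M$. Then there
is a branched affine manifold with the same boundary and the same Euler number
of $E$, all of whose walls are boxes of width $\delta$.
\end{prop}

\begin{proof}
Assume $M$ is connected, and let $B$ be an interior ball. Transversality to the
horizontal foliation satisfies the relative $h$-principle on open manifolds
(Gromov--Phillips). So we may deform the structure, relative to $\partial M$,
until it is genuine near $M\setminus\operatorname{int}B$. The developing map
restricts to an immersion $f$ of $\partial B$ whose framing extends over $B$. By
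Smale--Hirsch, $f$ is regularly homotopic to a round sphere, with the direction
into $B$ carried to the inward direction. Call this direction forward.

Write $f\to f'$ if, for every sufficiently small forward push $f''$ of $f'$,
there is a branched cobordism from $f$ to $f''$ with trivial linear holonomy
whose walls are boxes of width $\delta$. This relation is transitive, since a
cobordism starting at $f'$ contains all small forward pushes of $f'$. By Lemma
\ref{push}, it holds when $f$ and $f'$ differ only in a compact part of a patch
in which both are graphs over the same domain. Subdividing in time and using a
partition of unity, we may write any regular homotopy as a finite sequence of
such changes. Thus there is a cobordism from $f$ to a round sphere, which we
fill with a ball. We have replaced $B$ by a piece with trivial linear holonomy,
so the Euler number is unchanged.
\end{proof}

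\begin{lem}\label{bound}
(a) Let $\Theta$ be a closed cooriented hypersurface immersed in $\re^4$. Then
$24$ copies of $\Theta$ bound, on a prescribed side, a formal structure with
trivial holonomy.

(b) Let $\Theta$ be a closed cooriented surface immersed in $\re^3$, and develop
a neighborhood of $\Theta\times\re/\Z$ by (\ref{sweep}). Then two copies bound,
on a prescribed side, a formal structure whose linear holonomy fixes
$\partial/\partial t$.
\end{lem}

\begin{proof}
(a) The third framed bordism group is $\Z/24$. So the copies bound a connected
$M$ with a trivialization of $TM\oplus\re$ extending the given one. The
obstruction to destabilizing it is the degree of a map
$(M,\partial M)\to(S^4,*)$. Connected sum with $S^2\times S^2$ or with
$S^1\times S^3$ changes this degree by one, in opposite directions. So we may
make it zero. Extend the map to $\re^4$ arbitrarily.

(b) The second spin bordism group is $\Z/2$, and $\pi_2(SO(3))=0$. So two
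copies of $\Theta$ bound a $3$-manifold over which the framing extends. Extend
the map to $\re^3$ arbitrarily, multiply by $\re/\Z$, and apply (\ref{sweep}).
\end{proof}

In both cases Proposition \ref{realize} gives a branched filling with $e=0$.

\section{The plugs}\label{plugs}

\subsection{The standard tubes}
Fix the constants
$$a=\delta/5,\qquad b=a/100,\qquad \rho=b/1000,\qquad r=\rho/4.$$
We will need neighborhoods of $\Gamma_1$ which are very thin along the
horizontal leg. For $0<\eta\le1$, let $\psi$ be the homeomorphism of $\re^3$
which fixes $x$ and $z$, sends $y$ to $y/\eta$ for $y\le\eta/4$, fixes $y$ for
$y\ge1/2$, and is affine in between. It preserves $\Lambda_1$. Put
$N^\eta_s=\psi^{-1}N_s(\Gamma_1)$. \emph{Flat tubes} and \emph{bent tubes} are
defined respectively by
$$C_0=N_\rho(\Gamma_0),\quad A_0=\rho I;\qquad
C_1=N^\eta_\rho,\quad A_1=\rho\operatorname{diag}(1,1,\zeta).$$
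The constant $\zeta$ is provided by the next lemma.

\begin{lem}\label{saddle}
There are a constant $\zeta\in(0,1)$, independent of $\eta$, and compact
regions $\Omega_i\subset\operatorname{int}C_i$, whose interiors contain
$N_{r/2}(\Gamma_0)$ and $N^\eta_{r/2}$ respectively, such that no nonconstant
affine function has a local maximum on
$\{(e^{tA_i}w,t):w\in\Omega_i,\ t\in\re\}$.
\end{lem}

\begin{proof}
Let $B_0=N_r(\Lambda_0)$ and $B_1=\psi^{-1}N_r(\Lambda_1)$. For a large even
integer $p$, consider the strictly convex open sets
\begin{align*}
D_0&=\Big\{\Big(\frac x{1-r}\Big)^p+y^p+\Big(\frac z{1-r}\Big)^p<1\Big\},\\
D_1&=\Big\{\Big(\frac{x+1}{2-r}\Big)^p+\Big(\frac{y+1}{2-r}\Big)^p
+\Big(\frac z{1-r}\Big)^p<1\Big\}.
\end{align*}
Then $\Omega_i=B_i\setminus D_i$ satisfies the inclusions, with $p$ independent
of $\eta$.

Suppose $n(w)+ct$ has a local maximum. We may assume it is at a point $(q,0)$.
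Differentiating along $(e^{tA_i}q,t)$ shows that $n\ne0$ and
$n(A_i^2q)\le0$. Also $n$ has a local maximum on $\Omega_i$ at $q$. We show
that this forces $n(A_i^2q)>0$.

The set $B_i$ is a union of blocks with $0$ in their interiors. So the vector
$-A_i^2q$ at $q$ points into the interior of one of them, which settles the
case $q\notin\partial D_i$. Let $q\in\partial D_i$. If a plane through $q$ lies
in $B_i$ near $q$, then $n$ is constant on it, by strict convexity of $D_i$.
This excludes the interior of $B_i$ and the reentrant edge of $B_1$. On a face,
it makes $n$ the outward conormal, and again $n(A_i^2q)>0$.

The only other edge meeting $\partial D_i$ is the edge $x=-r$, $y=-\eta r$ of
$B_1$. Near it,
$$\Omega_1=\{x\ge-r,\ y\ge-\eta r,\ |z|\ge h(x,y)\},$$
where $h_x,h_y<0$ and $|h_x|$ is bounded below independently of $\eta$. If
$\zeta^2<r|h_x|$, then $-A_1^2q=\rho^2(r,\eta r,-\zeta^2z)$ lies in the
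interior of the tangent cone of $\Omega_1$. Thus $n(A_1^2q)>0$.
\end{proof}

\subsection{Filling with boundedly many boxes}

\begin{prop}\label{plug}
For each $\eta$ there is a branched affine manifold $F_\eta$ with $e(F_\eta)=0$
which has the same boundary as the disjoint union of two flat tubes and four
bent tubes of period $1$. It contains a neighborhood of the part of these tubes
over $C_i\setminus\operatorname{int}\Omega_i$. Its walls are boxes of width
$\delta$ with collars disjoint from this neighborhood, and their number is
independent of $\eta$.
\end{prop}

\begin{proof}
For the flat tubes, remove the part over $N_{r/2}(\Gamma_0)$ from both, and
fill by Lemma \ref{bound}(b) and Proposition \ref{realize}.

For the bent tubes we must control the dependence on $\eta$. Remove from
$\hat C_1$ the part over $N^\eta_{r/2}\cap\{y<\eta/8\}$. The remaining branch
curve is an arc in the plane $x=0$, with endpoints $(0,\eta/8,\pm1)$. Take a
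second copy, and compose its developing map with $(x,y,z)\mapsto(-x,-y,z)$,
which commutes with $A_1$. Connect the endpoints of the two arcs by attaching
the double covers of the two blocks
$$|x|\le r/4,\qquad|y|\le\eta/8,\qquad|z\mp1|\le r/4,$$
branched along their center lines in the $y$ direction. The branch curve is now
the square $\partial(\{0\}\times[-1,1]^2)$. Remove the double cover of its
$(r/8)$-neighborhood.

We obtain an unbranched $3$-manifold immersed in $\re^3$. Its boundary consists
of two copies of $\partial\hat C_1$, a torus around the square, and a surface
created by the first removal and the two blocks. The torus is independent of
$\eta$. The last surface is independent of $\eta$ in the coordinates
$(x,y/\eta,z)$, and this change of coordinates commutes with $A_1$. Take two
copies, multiply by $\re/\Z$ using (\ref{sweep}), and fill the unwanted
boundary components by Lemma \ref{bound}(b) and Proposition \ref{realize}. The
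same two fillings serve for all $\eta$.
\end{proof}

\section{Removing the bent boxes}\label{bent}

A bent box cannot be closed at once, since its collar does not contain a block
$P\supset\Lambda_1$ beyond its ends. We will lead any number of ends into open
space, at the cost of flat boxes and of just two new bent walls.

\subsection{Elbows}\label{elbow}
An \emph{elbow} is the wall of a window of the form
\begin{equation}\label{S}
|y|\le1,\quad|z|\le1+a,\quad
(x,t)\in\{0\}\times[-1,0]\cup[0,L]\times\{0\},
\end{equation}
with a collar which extends $4b$ in the $y,z$ directions and some small
$\beta>0$ in the $x,t$ directions.

To \emph{cut} an elbow, remove the part of the collar with $|x|,|t|<\beta$.
This leaves two straight stumps. Prolong each by $\beta/2$ and give it a flat
end, by abstractly attaching the terminal piece of the collar of a flat box. We
let this piece extend $2b$ in $y,z$ and $\beta/4$ in $x,t$. The elbow has now
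become two flat boxes of width $b$, and the manifold has acquired a boundary
$\Theta$ immersed in $\re^4$. After rescaling $x$ and $t$, \emph{the
hypersurface $\Theta$ is the same for all elbows}. The field
$\partial/\partial t$ extends over the pieces removed and added, so $e$ is
unchanged.

\subsection{Freeing the ends}

\begin{lem}\label{free}
For each $K$ there is an $\eta>0$ with the following property. Suppose we are
given bent boxes of width $\delta$ with $K$ ends in all. By operations within
their collars and in new sheets, which create only flat boxes of width $b$ and
two elbows, we can lengthen these boxes along their axes. Each lengthened box
has a collar with cross section $N^\eta_b$, and near each end its collar extends
over
\begin{equation}\label{room}
[-a,2]\times[-2\eta,2]\times[-2,2].
\end{equation}
\end{lem}

\begin{proof}
Beyond the $k$th end there are two disjoint copies of $N_\delta(\Lambda_1)$
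times an interval, one in each local sheet. We describe a construction on one
copy $U_k$ for each $k$. An identical and disjoint construction is made on the
other copies. Use coordinates $(\bar x,\bar y,z,t)$ on $U_k$, with time
normalized so that the interval is $(-L_k,1)$ for a large $L_k$, and the box ends
at $t=-L_k$.

Add sheets $W_0,\dots,W_K,W_\infty$, all with coordinates $(x,y,z,t)$. Put
$$t_k=-(a/64)^k,\qquad t_k'=at_k/8,\qquad t_k''=t_k'/4,$$
so that $t_k<t_k'<t_k''<t_{k+1}<0$. Relate the coordinates of $U_k$ to the
common ones by
$$x=4^k(\bar x-d_k(t)),\quad y=s_k\bar y-\frac k{4K},\quad
d_k(t)=\frac a2+\Big(2-\frac a2\Big)\frac t{t_k}.$$
Thus $d_k(t_k)=2$, and $a/2\le d_k<3a/4$ on $[t_k',0]$. Let $Y_k$ be the affine
function of $t$ with $Y_k(t_k)=a$ and $Y_k(t_k'/2)=0$. Starting from $s_0=1$,
choose $s_k>s_{k-1}$ so large that the descending plane $\bar y=Y_k(t)$ has
\begin{equation}\label{heights}
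y>2s_{k-1}+2\ \text{ for }t\le t_k',\qquad y<-2\ \text{ at }t=t_k''.
\end{equation}

Open the following windows, in the order listed.
\begin{itemize}
\item $G_k=\{-2a\le\bar x\le1+2a,\ |\bar y|\le2a,\ |z|\le1+3a,\ t=t_k\}$, with
mouths in $U_k$ and $W_{k-1}$.
\item $R_k=\{|\bar x|\le a,\ |z|\le1+2a,\ \bar y=Y_k(t)\}$, from the time when
$Y_k=1+a$ until $t_k''$. Its first mouth starts in $U_k$, passes through $G_k$,
and continues in $W_{k-1}$. Its second mouth is in $W_k$.
\item $S$, given by (\ref{S}) with $L=2\cdot4^K$. Its first mouth starts in
$W_0$, passes through $R_1,\dots,R_K$ in turn, and ends in $W_K$. Its second
mouth is in $W_\infty$.
\end{itemize}
These mouths avoid the earlier walls. Indeed, $R_k$ crosses $G_k$ in its
interior and ends before $t_{k+1}$. The window $G_k$ lies in $x<-4^k/2$, and so
misses $S$. By (\ref{heights}), $R_k$ is above $S$ until $t_k'$ and ends below
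it. Finally,
\begin{equation}\label{foot}
\text{for }t\in[t_k',t_k''],\text{ the $x$-range of $R_k$ contains }
[-4^ka,\,4^ka/4].
\end{equation}

Choose $0<\tau_1<\dots<\tau_K<1$ so small that $d_k>0.49a$ on $[0,\tau_K]$ for
all $k$. We claim that the prism $V_k=\Lambda_1\times(-L_k,\tau_k]$ continues
through the windows without meeting a wall, and that its points lie in the
following sheets.
\begin{itemize}
\item For $t<t_k$, a point is in $W_k$ if $R_k$ has descended past it, and
otherwise in $U_k$.
\item For $t_k<t<0$, a point with $x>0$ is in $W_\infty$. A point with $x<0$ is
in $W_j$, where $R_j$ is the last of $R_k,\dots,R_K$ to have descended past it,
and $j=k-1$ if none has.
\item For $t>0$, every point is in $W_K$.
\end{itemize}
At first, $R_k$ descends around the vertical leg of $V_k$. At time $t_k$, what
remains in $U_k$ has $\bar y\le a$ and passes through the interior of $G_k$. The
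horizontal leg has $|y|\le1/4$, so it then enters $x>0$ through the interior of
$S$. When $R_k$ reaches the level of this leg, the part with $x\le0$ has
$0\le\bar x<3a/4$ and passes through $R_k$. The side $\bar x=a$ of $R_k$ would
hit the leg at a point with $x>0$. But \emph{that part of the leg is in
$W_\infty$}, where $R_k$ has no mouth.

For $j>k$ and $t\ge t_j$, the prism $V_k$ lies in $x\ge-4^k\cdot3a/4$. So it
misses $G_j$. By (\ref{heights}) and (\ref{foot}), its part with $x\le0$ passes
through the interior of $R_j$. For $j<k$, the windows $G_j$ and $R_j$ end before
$t_k$ and have no mouths in $U_k$ or $W_k$. At $t=0$, the part of $V_k$ in
$W_\infty$ returns to $W_K$ through the second leg of $S$. This proves the
claim.

The prisms are disjoint. For $j<k$, the prisms $V_j$ and $V_k$ are in different
sheets before $t_k$. Afterward, the horizontal leg of $V_k$ is at least $1/(4K)$
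below $V_j$, and its vertical leg is at least $4^ka/4$ to the left of $V_j$. So
we may move the end of each box along $V_k$ to time $\tau_k$.

It remains to check the collars. The half-widths in $z$ of $V_k,S,R_k,G_k$ are
$1$, $1+a$, $1+2a$, $1+3a$. In the passages above, the margins are at least
$a/4$ in $\bar x$ for $R_k$, at least $a$ in $\bar x$ and $\bar y$ for $G_k$,
and at least $3/4$ in $y$ for $S$. Since $b=a/100$, the walls of $G_k$ and $R_k$
are flat boxes of width $b$, the axis of $R_k$ being its direction of motion.
The wall of $S$ is an elbow, for which we take $\beta<\tau_1$ very small. The
collar of $V_k$ has half-thickness $4^kb$ in $x$ along the vertical leg, and
$s_k\eta b$ in $y$ along the horizontal leg. So all the collars are disjoint
once $s_K\eta$ is small enough in terms of $K$.

At time $\tau_k$, all the windows and all $V_j$ with $j<k$ have ended. The block
(\ref{room}), in the coordinates $(\bar x,\bar y,z)$, lies in
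$x\ge-1.5a\cdot4^k$. For $j>k$, the collar along the vertical leg of $V_j$ lies
in $x\le-1.9a\cdot4^k$, and the collar along the horizontal leg lies below the
block if $\eta$ is small. So the block is unobstructed.
\end{proof}

\subsection{Results}

\begin{prop}\label{nobent}
Let $M$ be a closed $4$-manifold whose tangent bundle has a flat connection. For
some $\eta$ and $n$, there is a marked branched affine manifold $X$ with
$e(X)=\chi(M)$ whose walls are flat boxes of width $b$ and the cores of $4n$
bent tubes of period $1/n$. It has the same boundary as $F_\eta$ and contains
the neighborhood described in Proposition \ref{plug}. The bent tubes have
collars with cross section $N^\eta_{b/2}$.
\end{prop}

\begin{proof}
The order of the choices matters. Let $X_0$ be obtained from $M$ by Proposition
\ref{realize}. By Lemma \ref{bound}(a) and Proposition \ref{realize}, choose a
filling $Z$ of $24$ copies of the hypersurface $\Theta$ of Subsection
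\ref{elbow}. The number of bent boxes in $X_0\sqcup Z\sqcup F_\eta$ does not
depend on $\eta$. Increase it to a positive multiple $4n$ of $4$, by opening
bent windows between pairs of new sheets. Only now choose $\eta$, by Lemma
\ref{free} with $K=8n$.

Apply that lemma to all the bent boxes, including those in $Z$ and $F_\eta$.
This creates two elbows. Create $22$ more between pairs of new sheets. Cut all
$24$, and glue the resulting copies of $\Theta$ to $\partial Z$, which has not
been disturbed. Start with the zero marking, and close each bent box with period
$1/n$ and
$$P=[-a/2,3/2]\times[-\eta,3/2]\times[-3/2,3/2].$$
There is room for this, since $e^{sA_1}N^\eta_{b/2}\subset N_b^\eta$ for
$|s|\le1$. The new walls $\partial P$ are flat boxes of width $b$, provided we
take $y$ as their axis. Finally, $e(X)=e(X_0)=\chi(M)$.
\end{proof}

\section{Removing the flat boxes}\label{flat}

Closing a flat box creates two more. In this section we make that process stop.

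\begin{prop}\label{noflat}
Let $X$ be as in Proposition \ref{nobent}, or let $X$ be a flat torus. There is
an $N$ such that, for all large $m$, the operations of Section \ref{branched}
turn $X$ into a marked manifold with no boxes, with the same bent tubes, and
with between $1$ and $N$ flat tubes, all of period $1/m$.
\end{prop}

Put $\epsilon=1/m$ and $\lambda=e^{\rho\epsilon}$. In this section
$x_1,\dots,x_4$ denote affine coordinates, with basis $e_1,\dots,e_4$, and
``bounded'' means bounded independently of $m$ and of the number $K$ which
appears below.

\subsection{Loops and clasps}\label{loops}
Take a segment $[p,q]$ with direction $v$ in the regular part, and a linear
hyperplane $H$ transverse to $v$. Let $g$ be the affine map with $g(p)=q$ whose
linear part is $1$ on $v$ and $\lambda$ on $H$. Open a window with small mouths
in $p+H$ and $q+H$, identified by $g$. The segment becomes a closed geodesic
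with holonomy $g$. We call it a \emph{loop} with \emph{frame} $(v,H)$, and we
call the window its \emph{clasp}. Extend the marking by giving the loop the
value $\epsilon$.

Suppose that $p$ and $q$ are interior points of two more loops, both with frame
$(u,H')$, where $u\in H$ and $v\in H'$. Suppose also that the loop through $q$
is $\lambda$ times as long as the loop through $p$. Then $g$ conjugates the
holonomy of one to that of the other. Take the mouths of the first clasp to be
a small rectangle in $H\cap H'$ times a short interval in the direction $u$. As
in Subsection \ref{closing}, move its wall by (\ref{sweep}) and join its two
ends along the new loops. The wall becomes a flat tube of period $\epsilon$,
compatibly with the marking. We say that the clasp has been \emph{absorbed}, or
\emph{traded} for the clasps of the two new loops.

We first lay out all the segments for a finite sequence of trades. Each must
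miss the earlier ones, except for containing its point $p$ or $q$. Afterward we
choose the sizes of the clasps, from last to first, each much smaller than
those which absorb it. The tubes are then disjoint and as close to the segments
as we like.

Say a clasp is \emph{near} $x$ if its segment lies in a small neighborhood of
$x$. We use three kinds of trade.
\begin{enumerate}
\item[(i)] Using very short loops, any clasp can be traded for one near $p$ and
one near $q$.
\item[(ii)] Two rounds of such trades change a frame $(v,H)$ to any prescribed
frame $(v'',H'')$. For the intermediate frame, take $u\in H\cap H''$ outside the
span of $v$ and $v''$, and take $H'$ containing $v$ and $v''$ but not $u$. Such
a $u$ exists because $\dim(H\cap H'')\ge2$ and $v\notin H$.
\item[(iii)] If $x$ is interior to an unobstructed segment $[x',x'']$, a clasp
near $x$ can be traded for a bounded number of clasps near $x'$ and $x''$.
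First use (ii) to make $H$ contain the direction of the segment. Then use two
loops close to the segment, and then (i). The directions in which these two
loops would meet an earlier segment form a set of dimension at most one, which
we avoid by perturbing $u$ in the $2$-sphere of directions in $H$.
\end{enumerate}

\subsection{Shrinking a box}\label{shrink}
Consider a flat box $\partial(\Lambda_0\times[0,T])$ of width $b$. Close it at
times $-\rho$ and $T+\rho$, with $P$ given by $|x|,|z|\le1+b/2$ and $|y|$ very
small. This is allowed, since rescaling $y$ commutes with $A_0$. Close each of
the two new boxes with axis $x$, using windows which extend to $|z|=1+5b/8$ and
are very thin in $y$ and $t$. Close each of the four new boxes with axis $z$, at
$z=\pm(1+3b/4)$. Here we ignore factors of $\lambda$, which tend to $1$.

The eight windows of the last step are clasps, and they can be made arbitrarily
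small without moving their segments. So the box is replaced by seven flat tubes
and eight clasps. Apart from thin neighborhoods of the eight segments, all the
tubes and all the changes lie in the $3\rho$-neighborhood of the old wall and
in an arbitrarily small neighborhood of the \emph{end rectangles}
$$|x|\le1+b/2,\quad y=0,\quad|z|\le1+5b/8,\quad t\in\{-\rho,T+\rho\}$$
in the two sheets. The endpoints of the eight segments have $|z|$ close to
$1+3b/4$, so they lie outside both neighborhoods.

\subsection{Reservoirs}
The next lemma supplies any number of loops at a bounded cost.

\begin{lem}\label{reservoir}
Let $[p,q]$ be a segment of length greater than $2$ in the direction $e_4$, and
let $K\ge2$. For all small $d>0$, operations in small neighborhoods of $p$ and
$q$ turn the segments $[p,q]+kde_1$, $1\le k\le K$, into loops with frame
$(e_4,e_4^\perp)$, and leave only $21$ flat tubes and $24$ clasps. If the
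segments $p+[-\frac12,\frac12]e_4$ and $q+[-\frac12,\frac12]e_4$ are otherwise
unobstructed, these clasps can be traded for a bounded number near the four
points $p\pm e_4/2$, $q\pm e_4/2$.
\end{lem}

\begin{proof}
Take $p=0$. Form the $k$th loop using a window whose mouth near $p$ is
$$|x_1-kd|\le d/4,\qquad|x_2|,|x_3|\le d,\qquad x_4=0.$$
Regard its wall as a flat box with axis $x_2$. For $d'$ slightly larger than
$d$, open one more window near $p$, with mouth
$$d/2\le x_1\le(K-\tfrac12)d,\qquad x_2=d',\qquad|x_3|\le2d,\qquad|x_4|\le d$$
and with second mouth its translate by $(d,-2d',0,0)$. Near $q$, open the
corresponding window at $x_2=\lambda d'$, with translation
$(d,-2\lambda d',0,0)$. For every $k<K$, these two translations match the front
end of the $k$th box with the back end of the next, compatibly with the gluing
maps of the loops. Join all these pairs of ends. The marking extends, with value
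$0$ on the two extra windows, because the $K$ loops have the same value.

The $K$ boxes have become one long flat box of width $b$. The two extra windows
are flat boxes of width $b$ with axis $x_1$. Shrink these three boxes as in
Subsection \ref{shrink}, each time with $x_3$ in the role of $z$. The $K$ loops
are not disturbed.

Consider the line parallel to $e_4$ through an endpoint of one of the $24$
resulting segments. For the two extra windows, $|x_3|$ on this line is larger
than on any of the walls or end rectangles. For the long box, $|x_3|$ is larger
than on its own wall and end rectangles, and $x_1$ is outside the range of the
adjacent extra mouth. So the line meets none of the changes, except possibly
the thin segments. We may therefore apply (i) and (iii) along it.
\end{proof}

\subsection{Moving the clasps}\label{moving}
We first define a compact set $X^\circ$ in the regular part of $X$. Near
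$\partial X$, remove the part over $C_i\setminus\Omega_i$. For each flat box,
round the edges and corners of the wall with radius $b/10$ within its
hyperplane, and remove the open Euclidean $0.09b$-neighborhood of the result.
This set contains the $3\rho$-neighborhood of the wall and lies in its
$(b/4)$-neighborhood. For each bent tube, do the same to $\Gamma_1$ in $\re^3$,
and then apply $\psi^{-1}$ and (\ref{sweep}). The set removed contains the tube.

No nonconstant affine function has a local maximum on $X^\circ$. Near
$\partial X$ this is Lemma \ref{saddle}. The rest of $\partial X^\circ$ is
$C^1$, and each of its points lies on a meridian ellipse which curves toward the
removed side. So $X^\circ$ has nearby points on both sides of the tangent
hyperplane.

It follows that each point of $X^\circ$ lies in the interior of an arbitrarily
small convex polytope with vertices in the interior of $X^\circ$. Cover
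$X^\circ$ by the interiors of finitely many such polytopes. Take them to lie in
charts which miss $\partial X$, the bent tubes, and the $3\rho$-neighborhoods of
the boxes, and take their vertices distinct and off the end rectangles. Around
the vertices choose small disjoint cubes in $X^\circ$ missing the end
rectangles, each with coordinates $[-4,4]^4$. Let $O$ be the union of their
central parts $(-\frac1{10},\frac1{10})^4$. Let $\Sigma$ be the union of the end
rectangles and, in each cube, of the sets
$$\{\pm1,\pm2\}^4\qquad\text{and}\qquad
\Pi=\{\pm1,\pm2\}^2\times[-3,3]\times[-\tfrac15,\tfrac15].$$

Say that the points of $O$ \emph{reach} $O$. Inductively, say that $x$ reaches
$O$ if it is interior to a segment, in one of our charts and disjoint from
$\Sigma$, whose two endpoints reach $O$.

\begin{lem}\label{reach}
Every point $x\in X^\circ\setminus\Sigma$ reaches $O$.
\end{lem}

\begin{proof}
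In a chart, $x$ is a convex combination of points $v_1,\dots,v_j\in O$ with
positive coefficients. We induct on $j$. The point $x$ lies on a segment from
$v_1$ to a convex combination $x'$ of the others. Since $\Sigma$ has dimension
two, an arbitrarily small rotation about $x$ makes this segment miss $\Sigma$.
Translate $v_2,\dots,v_j$ by the displacement of $x'$, and apply the inductive
hypothesis.
\end{proof}

Apply the lemma to the following finite set of points: the limits as
$m\to\infty$ of the endpoints produced by shrinking the boxes of $X$, and the
points $\xi\pm e_4/2$ with $\xi\in\{\pm1,\pm2\}^4$ in each cube. We get a fixed
finite family of segments at positive distance from $\Sigma$. By (iii), a clasp
near any of these points can be traded for a bounded number of clasps in $O$,
along segments which avoid a fixed neighborhood of $\Sigma$.

\subsection{Proof of Proposition \ref{noflat}}
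Let
$$I=[-1,2],\qquad I'=[-2,-2+3\lambda],$$
so that $I'$ is $\lambda$ times as long as $I$. Let $\mathcal E$ be the set of
their four endpoints, which tends to $\{\pm1,\pm2\}$. In each cube, and for each
$\alpha\in\mathcal E^3$, apply Lemma \ref{reservoir} to $\{\alpha\}\times I$ if
$\alpha_3<0$, and to $\{\alpha\}\times I'$ if $\alpha_3>0$. Use the same $K$
and $d$ throughout, with $Kd$ very small. Shrink all the boxes of $X$. There are
now a bounded number of clasps. By Subsection \ref{moving}, trade them for a
bounded number in $O$, using segments which miss the reservoir loops.

By (ii), give each clasp the frame $(e_3,e_3^\perp)$, and then trade once more
to get the frame $(e_4,e_4^\perp)$. Choose the endpoints of these last two
rounds of segments generically. Then the endpoints of the final segments have
distinct values of $x_4$, and within the cube the plane through each endpoint
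parallel to $e_1,e_2$ meets no other segment. The number of clasps is bounded
independently of $K$. So we may take $K$ to exceed it, and give each clasp its
own index $k\le K$.

Now absorb the clasp of index $k$ in four rounds, with frames $(e_j,e_j^\perp)$
for $j=1,2,3,4$. In round $j$, for each clasp with segment $[p,q]$, use the loop
through $p$ on which $x_j$ ranges over $I$, and the loop through $q$ on which
$x_j$ ranges over $I'$. In round $1$, translate both intervals by $kd$. The
conditions for absorption hold in each round. The loops needed in round $4$ lie
over points $\alpha+kde_1$ with $\alpha\in\mathcal E^3$, and their intervals are
$I$ or $I'$ according to the sign of $\alpha_3$. These are sixteen distinct
reservoir loops. They already exist, so \emph{the fourth round creates no new
clasps}.

The segments used are disjoint as required. Those of the first three rounds form
a tree in each of the distinct levels of $x_4$. Rounds $1$ and $2$ take place in
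the planes just mentioned. Round $3$ takes place near $\Pi$, which the earlier
trades avoid. A segment of round $3$ meets the reservoir loops that are actually
used only at its two endpoints, since it is determined by its values of $x_1$
and $x_2$. Unused reservoir loops carry no walls and do not matter.

All the clasps have now been absorbed. The number of flat tubes is positive and
bounded, and each has period $1/m$. \qed

\section{Gluing}\label{glue}

\begin{thm}\label{precise}
Let $M$ be a closed oriented smooth $4$-manifold whose tangent bundle has a flat
connection. Then there is a closed oriented affine $4$-manifold, possibly
disconnected, whose Euler characteristic is a positive integer multiple of
$\chi(M)$.
\end{thm}

\begin{proof}
Apply Proposition \ref{noflat}, with the same large $m$, to the manifold of
Proposition \ref{nobent} and to a flat torus. We obtain marked manifolds $X_1$
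and $X_2$ with $N_1$ and $N_2$ flat tubes, where $N_1\le2m$ and $N_2\ge1$. The
manifold $X_2$ is closed, has no bent tubes, and has $e(X_2)=0$.

Let $Y$ be the disjoint union of $N_2$ copies of $X_1$ and $2m-N_1$ copies of
$X_2$. Then $e(Y)=N_2\chi(M)$. Its boundary is that of $2N_2$ flat tubes and
$4N_2$ bent tubes of period $1$. Its walls are the cores of $2mN_2$ flat tubes
of period $1/m$ and $4nN_2$ bent tubes of period $1/n$.

The marking takes values in $\frac1\nu\Z/\Z$ for some common multiple $\nu$ of
$m$ and $n$. Let $\tilde Y$ be the associated cover of degree $\nu$. Each
boundary component lifts to $\nu$ copies of itself. A tube of period $1/k$ lifts
to $\nu/k$ tubes of period $1$. Therefore $\tilde Y$ contains exactly $2\nu N_2$
flat tubes and $4\nu N_2$ bent tubes, all of period $1$, and it has the same
boundary as their disjoint union.

Remove the interiors of the tubes, and glue the new boundary components to the
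old ones in pairs of the same type. Each old component has the inner side of the
model hypersurface as a neighborhood, and each new one has the outer side. So
the affine structures match. The result $Y'$ is closed and has no walls. The
field $\partial/\partial t$ extends over the removed tubes and is preserved by
the gluing maps. Hence
$$\chi(Y')=e(Y')=e(\tilde Y)=\nu N_2\,\chi(M).\qedhere$$
\end{proof}

For Smillie's manifold $\chi(M)\ne0$, so some component of $Y'$ has nonzero
Euler characteristic. This proves Theorem \ref{main}.

\end{document}
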